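\documentclass[10pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\sd}{\mathsf d}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Interacting rarefaction waves with vacuum]{Structural stability of interacting centered rarefaction waves with vacuum in two dimensions}
\author{Claude}
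\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether the expansion of a wedge of gas into vacuum, a two-dimensional Riemann problem with two interacting rarefaction waves, persists when self-similarity is broken. For the isentropic Euler equations with $1<\gamma\le2$ we prove that it does, for every opening angle less than $\pi$. Arbitrary smooth irrotational data with positive density on a curvilinear polygon with convex corners generate, for a short time, a shock-free flow with one fan per side and one interaction region per corner. The flow is unique among bounded weak solutions whose energy does not exceed its initial value, and its vacuum boundary is given explicitly in terms of the wedge flows. Near each corner it converges to the self-similar flow at the rate $O(t)$, with a complete expansion that is uniform up to vacuum. For $2<\gamma<3$ the first correction in this expansion can be unbounded.

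The proof rests on an oscillation estimate in the hodograph plane, which shows that every wedge flow approaches Suchkov's explicit solution at vacuum. This determines the indicial roots of the linearized problems and yields approximate solutions of infinite order. They are corrected in charts where the vacuum lies at infinite distance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and its motivation}
Let a gas at rest fill a wedge, with vacuum outside, and remove the two walls. Each face emits a centered rarefaction wave. The fans cross at once, and where they interact the density falls to zero along a curved free boundary. This flow depends only on $x/t$. It is a building block of the two-dimensional Riemann problem, and for the shallow water equations it describes a dam break at a corner. We ask whether it survives when the walls are curved and the gas is not uniform.

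The equations are
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho v)=0,\qquad
\partial_t(\rho v)+\dv(\rho v\otimes v)+\nabla(\rho^\gamma/\gamma)=0,\qquad x\in\R^2 .
\end{equation}
We write
\[
\kappa=\frac{\gamma-1}2,\qquad \mu=\frac{\kappa}{1+\kappa},\qquad \beta=\frac1{2\mu},\qquad
c=\rho^\kappa,\qquad h=\frac{c^2}{2\kappa},\qquad D_t=\partial_t+v\cdot\nabla .
\]
An irrotational flow has $v=\nabla\phi$ and $h=-\partial_t\phi-\frac12|\nabla\phi|^2$. In the gas, \eqref{euler} becomes
\begin{equation}\label{pot}
\cP(\phi):=-(D_th+2\kappa h\dv v)
=\partial_t^2\phi+2v\cdot\nabla\partial_t\phi+\nabla^2\phi(v,v)-c^2\Delta\phi=0 .
\end{equation}

The existing theory of structural stability concerns data that jump across one smooth curve. The leading profile then solves a one-dimensional Riemann problem and is explicit. At a corner the leading profile solves a nonlinear partial differential equation, and it is only piecewise smooth. Besides the limits $t\to0$ and $c\to0$, one must control the two rays along which the unknown characteristic boundaries of the interaction region run into the vacuum.

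\subsection{Preparations for the main theorem}\label{sec:prep}

\smallskip\noindent\textbf{Initial data.}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain whose boundary consists of finitely many smooth closed arcs, the \emph{sides}. They meet at \emph{corners} with interior angles in $(0,\pi)$. The curvature of the sides may have either sign. Let $\rho_0,\phi_0\in C^\infty(\overline\Omega)$ with $\rho_0>0$ on $\overline\Omega$, and put $c_0=\rho_0^\kappa$, $v_0=\nabla\phi_0$. The data are
\begin{equation}\label{data}
(\rho,\rho v)|_{t=0}=(\rho_0,\rho_0v_0)\ \text{ in }\Omega,\qquad (\rho,\rho v)|_{t=0}=(0,0)\ \text{ outside }\Omega .
\end{equation}

\smallskip\noindent\textbf{Reference profiles.}
At a corner $a$, replace $\Omega$ by its tangent wedge and the data by their values at $a$. The resulting \emph{wedge flow} has potential $t\Phi_a(\xi)$, where $\xi=(x-a)/t$. We denote its state by $(\rho_a,v_a,c_a)(\xi)$. It consists of a constant state, two planar fans and a curvilinear triangle $\cT_a$ in which the fans interact. Two sides of $\cT_a$ are characteristic, and the third is an arc $\cV_a$ of the vacuum boundary. Section~\ref{sec:wedge} constructs this flow.

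\smallskip\noindent\textbf{The boundary curve.}
On a side with outer unit normal $\nu$, define the escape velocity
\[
V=v_0+\kappa^{-1}c_0\nu .
\]
The arc $\cV_a$ joins the two one-sided limits of $V$ at $a$. Let $\Gamma(t)$ be the union of the arcs $\{x+tV(x)\}$, one for each side, and the arcs $a+t\cV_a$, one for each corner.

\smallskip\noindent\textbf{Weak solutions.}
An \emph{admissible solution} is a distributional solution of \eqref{euler}, \eqref{data} with $\rho\ge0$ and $v$ bounded, with $\rho$ bounded, and whose energy $\int\bigl(\frac12\rho|v|^2+\frac{\rho^\gamma}{\gamma(\gamma-1)}\bigr)dx$ is at most its initial value for almost every $t$. Such a solution may have shocks and vorticity.

\subsection{Main theorem}

\begin{theorem}[Structural stability of the expansion from a corner]\label{main}
Let $1<\gamma\le2$, and let the data be as above. There are $T>0$ and an admissible solution on $[0,T]\times\R^2$ with the following properties for $0<t\le T$.

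\smallskip\noindent\textbf{(i) Vacuum boundary.}
The set $\{\rho(t)>0\}$ is a Lipschitz domain $\Omega(t)$ with boundary $\Gamma(t)$. The functions $c$ and $v$ are continuous on its closure, and $c=0$ on $\Gamma(t)$.

\smallskip\noindent\textbf{(ii) Wave pattern.}
Characteristic surfaces divide the gas into a core, one fan for each side, and one interaction region for each corner. The flow has a $C^1$ potential $\phi$, which is smooth on the closure of each region wherever $c>0$. Energy is conserved.

\smallskip\noindent\textbf{(iii) Stability.}
In the gas, $|\nabla_{t,x}(c,v)|\le C/t$ and $\nabla v\ge-C$. For each corner $a$ and each $R$,
\begin{equation}\label{rate}
\sup_{|\xi|\le R}\bigl|(\rho,\rho v)(t,a+t\xi)-(\rho_a,\rho_av_a)(\xi)\bigr|\le C_Rt .
\end{equation}
In the variable $\xi$, the characteristic sides of the interaction region lie within distance $Ctc_a$ of those of $\cT_a$. In that region,
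\begin{equation}\label{expansion}
\phi=\phi_0(a)+t\Phi_a(\xi)+t^2c_a(\xi)^2\psi(t,\xi),\qquad
|\partial_t^i(c_a\nabla_\xi)^j\psi|\le C_{ij}\quad\text{for all }i,j,
\end{equation}
where $\Phi_a$ and $c_a$ are continued smoothly across the characteristic sides of $\cT_a$.

\smallskip\noindent\textbf{(iv) Uniqueness.}
Every admissible solution with the same data coincides with this one.
\end{theorem}

No smallness is assumed. The range of $\gamma$ includes $7/5$, $5/3$ and the shallow water value $2$.

The theorem gives a two-dimensional counterpart of the pattern rarefaction--vacuum--rarefaction. Let smooth arcs leave the origin in distinct directions and divide a disc into sectors $S_i$ of opening less than $\pi$. On each closed sector prescribe smooth irrotational data of positive density, with values $(c_i,v_i)$ at the origin. Set
\[
\widehat S_i=\{\xi:\ (\xi-v_i)\cdot\nu\le c_i/\kappa\ \text{ for both outer normals $\nu$ of $S_i$ at the origin}\}.
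\]

\begin{corollary}[Two-dimensional Riemann problem with vacuum]\label{cor}
Let $1<\gamma\le2$, and suppose that the sets $\widehat S_i$ are pairwise disjoint. Then the Cauchy problem has a solution near $(t,x)=(0,0)$ that is continuous for $t>0$. It consists of one copy of the pattern in Theorem~\ref{main} for each sector, and the copies are separated by vacuum. It converges to the self-similar Riemann solution as in \eqref{rate}.
\end{corollary}

The restriction on $\gamma$ cannot be removed from \eqref{expansion}.

\begin{proposition}\label{sharp}
Let $2<\gamma<3$. Take a corner at the origin with straight sides and interior angle $\arccos\kappa$, near which $c_0=1$ and $\phi_0=|x|^2/2$. Let $\Phi_1$ be the coefficient of $t^2$ in the expansion of the potential, as determined by the linearized equation and by continuity across the characteristics. Then $\sup_{\cT_a}|\Phi_1|/c_a^2=\infty$.
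\end{proposition}

\begin{remark}
Proposition~\ref{sharp} does not exclude a solution with a different structure at vacuum, and we do not determine what happens for $\gamma>2$. We also do not treat vorticity, which would add a characteristic surface inside the interaction region, or reentrant corners, where the fans collide.
\end{remark}

\subsection{Previous works}

\smallskip\noindent\textbf{Jumps across a smooth surface.}
Shocks were constructed by Majda \cite{Ma1}, rarefaction waves by Alinhac \cite{Al}, and supersonic vortex sheets by Coulombel and Secchi \cite{CS}. Chen and Li \cite{CL} combined several waves. Luo and Yu \cite{LY} obtained estimates without loss of derivatives for irrotational rarefaction waves, and Jia and Luo \cite{JL1} treated vorticity and mixed patterns. These results stay away from vacuum.

\smallskip\noindent\textbf{Rarefaction waves and vacuum.}
Bautin and Deryabin \cite{BD} studied the outflow into vacuum by power series in the analytic class. Chen and Chen \cite{CC} proved uniqueness of planar rarefaction waves with vacuum among bounded entropy solutions, and Serre \cite{Ser} discussed when a vacuum boundary moves freely. Our starting point is the paper of Jia and Luo \cite{JL2}. They prove structural stability of the planar pattern rarefaction--vacuum--rarefaction under small perturbations, which may have vorticity, for $\gamma\in(1,1.3]\cup\{7/5,5/3\}$. They also announce the range $1<\gamma\le5/3$. The powers $c^{l\beta}$ in Section~\ref{sec:fan} appear in their profile equations. Their fans do not interact.

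\smallskip\noindent\textbf{The two-dimensional Riemann problem.}
The wave patterns were classified conjecturally by Zhang and Zheng \cite{ZZ}. Suchkov \cite{Su} found an explicit wedge flow for one special angle; see also Levine \cite{Le}. Li \cite{Li} and Li and Zheng \cite{LZ} constructed the wedge flow for general angles by the hodograph method. Direct proofs were given in \cite{CZ,LYZ}, and \cite{LS} is a recent work on nonconvex gases. These papers, like those on shock reflection \cite{CF}, work within the self-similar class. We know of no earlier proof that an interaction of rarefaction waves in a two-dimensional Riemann problem persists under perturbations that are not self-similar.

\subsection{Ideas of the proof}

\smallskip\noindent\textbf{The wedge flow at vacuum.}
In the hodograph plane the two characteristic angles solve a linearly degenerate system. This formulation and its invariant regions go back to \cite{Li,LZ}. We read the system as a relaxation between two quantities and prove that their oscillation decays on shrinking windows. Hence, whatever the opening angle, the flow approaches Suchkov's solution at vacuum at a power rate, with all scaled derivatives.

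\smallskip\noindent\textbf{Indicial roots.}
Each term of the expansion in $t$ solves a linear Goursat problem, whose coefficients therefore have limits at vacuum. For the first term the product of the two indicial roots is $(1-\kappa)(1-2\kappa)/\kappa^2$. This is the source of the condition $\gamma\le2$. The moving characteristic boundaries are handled by one scalar condition: the difference of two adjacent potentials must have critical value zero across their interface.

\smallskip\noindent\textbf{Correction.}
On the time scale $t$ and the length scale $tc$, the equation is uniformly hyperbolic and the vacuum is infinitely far away. Errors then grow at most like a power of $t$, so a residual of infinite order can be removed. Correcting an accurate approximate solution is the strategy of \cite{Al}, and we use Rendall's reduction \cite{Re} of characteristic data to Cauchy data. Uniqueness follows from the relative energy method \cite{Da,DP,CC}.

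\subsection{Organization of the paper}
Section~\ref{sec:wedge} analyzes the wedge flow. Section~\ref{sec:approx} builds the approximate solutions, and Section~\ref{sec:exact} corrects them. Section~\ref{sec:completion} assembles the solution and proves the three results above. Except in Section~\ref{sec:threshold}, we assume $0<\kappa\le\frac12$. The time $T$ is decreased finitely many times.

\section{The wedge flow up to vacuum}\label{sec:wedge}

By the symmetries of \eqref{euler}, we may assume that $a=0$, $\phi_0(0)=0$, $v_0(0)=0$ and $c_0(0)=1$. We may also assume that the outer normals $\nu_1,\nu_2$ at the corner have polar angles $-\vartheta_0/2$ and $\vartheta_0/2$. Here $\vartheta_0\in(0,\pi)$ is $\pi$ minus the interior angle. We drop the subscript $a$. The planar fans are given by
\begin{equation}\label{planar}
\Phi^j=\frac{(\xi\cdot\nu_j+1)^2}{2(1+\kappa)}-\frac1{2\kappa},\qquad
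v=\frac{1-c}{\kappa}\nu_j,\qquad \xi\cdot\nu_j=v\cdot\nu_j-c,\qquad 0<c\le1 .
\end{equation}

\subsection{The hodograph system}
For $0<\vartheta<\pi$ put
\[
k=\cot\frac\vartheta2,\qquad F=k\Bigl(1+\frac{\cos\vartheta}\kappa\Bigr),\qquad G=kF,\qquad
\vartheta_*=\arccos(-\kappa)\in\Bigl(\frac\pi2,\frac{2\pi}3\Bigr].
\]
The function $\omega=F/(\vartheta_*-\vartheta)$ is continuous and positive on $(0,\pi)$. Using $\cos\vartheta=(k^2-1)/(k^2+1)$, one finds
\begin{equation}\label{Fid}
F'(\vartheta_*)=-\frac{1-\kappa}\kappa,\qquad G-1-F'=\beta(3k^2-1).
\end{equation}

We work on the triangle
\[
\cT=\{(c,y):\ 0<c\le1,\ |y|\le\kappa^{-1}(1-c)\sin(\vartheta_0/2)\}.
\]
Its vertex is $P=(1,0)$. Its sides in $y\le0$ and $y\ge0$ are $B_1$ and $B_2$. The unknowns are two angles $\theta_1,\theta_2$. With $\vartheta=\theta_2-\theta_1$ and
\[
d_j=-c\,\partial_c+\kappa^{-1}c\sin\theta_j\,\partial_y ,
\]
the problem is
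\begin{equation}\label{hodo}
d_2\theta_1=-F(\vartheta),\qquad d_1\theta_2=F(\vartheta),\qquad
\theta_1|_{B_1}=-\tfrac{\vartheta_0}2,\qquad \theta_2|_{B_2}=\tfrac{\vartheta_0}2 .
\end{equation}
Thus $B_j$ is an integral curve of $d_j$, and $\tau=-\log c$ is the parameter along both families. The $d_2$-curves start on $B_1$, and the $d_1$-curves start on $B_2$. The reflection $(y,\theta_1,\theta_2)\mapsto(-y,-\theta_2,-\theta_1)$ exchanges the two families. For $\vartheta_0=\vartheta_*$ the angles are constant, which gives Suchkov's solution.

Since $\cos\theta_1+\cos\theta_2=-k(\sin\theta_1-\sin\theta_2)$, equations \eqref{hodo} give
\begin{equation}\label{comm}
[d_2,d_1]=(G-1)(d_1-d_2).
\end{equation}
Let $p_1=d_1\theta_1$ and $p_2=-d_2\theta_2$, so that $d_j\vartheta=F-p_j$. By \eqref{Fid} and \eqref{comm},
\begin{equation}\label{peq}
d_2p_1=(F'+G-1)p_1+\beta(3k^2-1)F,\qquad p_1|_{B_1}=0,
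\end{equation}
and $p_2$ satisfies the symmetric equation.

A \emph{symbol} on $\cT$ is a smooth function for which all derivatives $(c\partial_c)^i(c\partial_y)^j$ are bounded. The symbols form a Fr\'echet algebra $\cS$.

\subsection{Decay at vacuum}

\begin{proposition}\label{decay}
Problem \eqref{hodo} has a smooth solution on $\cT$. The angles $-\theta_1$, $\theta_2$ and $\vartheta$ stay in a compact subset of $(0,\pi)$. For some $\alpha\in(0,\frac14]$,
\[
\vartheta-\vartheta_*\in c^\alpha\cS,\qquad d_i\theta_j\in c^\alpha\cS .
\]
\end{proposition}

\begin{proof}
\emph{1. Existence.}
The Goursat problem for a strictly hyperbolic diagonal system has a local smooth solution. It continues as long as its $C^1$ norm is bounded and the system stays uniformly strictly hyperbolic \cite{LiYu}. Put $f=\theta_1$ and $g=\theta_2-\vartheta_*$. Then
\begin{equation}\label{relax}
d_2f=\omega(g-f),\qquad d_1g=\omega(f-g).
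\end{equation}
By the maximum principle, $f$ and $g$ lie between $-\vartheta_0/2$ and $\vartheta_0/2-\vartheta_*$. So $-\theta_1$ and $\theta_2$ lie between $\vartheta_0/2$ and $\vartheta_*-\vartheta_0/2$, and for some $\delta>0$,
\begin{equation}\label{speeds}
\sin\theta_1\le-\delta,\qquad \sin\theta_2\ge\delta .
\end{equation}
Also $\vartheta$ lies between $\vartheta_0$ and $2\vartheta_*-\vartheta_0>0$. This confines $\vartheta$ to a compact subset of $(0,\pi)$ if $\vartheta_0\ge\vartheta_*$.

Suppose $\vartheta_0<\vartheta_*$. As long as $\vartheta\le\vartheta_*\le2\pi/3$, the source in \eqref{peq} is nonnegative, so $p_1,p_2\ge0$. Then $d_j(\vartheta_*-\vartheta)\ge-\omega(\vartheta_*-\vartheta)$ for $j=1,2$. Hence $\vartheta<\vartheta_*$ persists.

In both cases the linear equation \eqref{peq} bounds $p_1,p_2$ on each set $\{c\ge\epsilon\}$. The solution is therefore global.

\smallskip\emph{2. Decay of the oscillation.}
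Extend the solution to all $y\in\R$. Set $f=g=-\vartheta_0/2$ beyond $B_1$, and $f=g=\vartheta_0/2-\vartheta_*$ beyond $B_2$. Then $f$ jumps only across the $d_2$-curve $B_2$, and $g$ jumps only across the $d_1$-curve $B_1$. So \eqref{relax} holds along all characteristics, and \eqref{speeds} remains valid.

Fix $y_0$ and let $I(c)=\{|y-y_0|\le c/\kappa\}$. Backward characteristics that start in these windows stay in them. Let $\osc(c)$ be the length of the smallest interval containing the values of both $f$ and $g$ on $\{c\}\times I(c)$. By the maximum principle, $\osc$ is nondecreasing in $c$. With $\epsilon=\delta/4$, we claim that
\begin{equation}\label{oscdecay}
\osc(\epsilon c_1/2)\le(1-\eta)\osc(c_1)\qquad(0<c_1<1),
\end{equation}
where $\eta>0$ is independent of $c_1$ and $y_0$.

The equations are invariant under dilations of $(c,y)$, so we rescale $c_1$ to $1$. Let $[m,M]$ be the interval that defines $\osc(1)$, and let $A=[y_0-\delta/(2\kappa),y_0]$. On at least half of $A$, either $M-g(1,\cdot)$ or $g(1,\cdot)-m$ is at least $\frac12\osc(1)$. The two cases are symmetric, and we take the first. The functions $u=M-f$ and $w=M-g$ solve \eqref{relax} and are nonnegative in the windows.

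Label each $d_1$-curve by its position $\lambda$ at $c=1$. At $c=1$ we have $d_2\lambda=\kappa^{-1}(\sin\theta_2-\sin\theta_1)$. By \eqref{comm},
\[
d_1(d_2\lambda)=(G-1)\,d_2\lambda .
\]
The function $d_2\lambda$ is continuous across $B_2$, because $d_2$ is tangent to $B_2$. Hence $0<d_2\lambda\le C$ for $\epsilon/2\le c\le1$.

Take a $d_2$-curve that ends in $\{c\}\times I(c)$ with $\epsilon/2\le c\le\epsilon$. By \eqref{speeds}, the value of $\lambda$ on it is at most $y_0-\delta/(2\kappa)$ at the level $1$, and at least $y_0$ at its endpoint. So it crosses all $d_1$-curves with labels in $A$. At each crossing $w\ge C^{-1}w(1,\lambda)$, because $d_1w\ge-\omega w$. Integrating $d_2u=\omega(w-u)$, we find at the endpoint
\[
u\ge C^{-1}\int w\,d\tau\ge C^{-1}\int_Aw(1,\lambda)\,d\lambda\ge C^{-1}\osc(1).
\]
Now integrate $d_1w=\omega(u-w)$ from $c=\epsilon$ to $c=\epsilon/2$. This gives the same lower bound for $w$ on $\{\epsilon/2\}\times I(\epsilon/2)$, and proves \eqref{oscdecay}. Iteration gives $|\vartheta-\vartheta_*|=|g-f|\le Cc^\alpha$, and we may assume $\alpha\le\frac14$.

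\smallskip\emph{3. Derivatives.}
Let $N\ge0$. Suppose that all words in $d_1,d_2$ of length $1,\dots,N$, applied to $\theta_1$ or $\theta_2$, are $O(c^\alpha)$. A word of length $N+1$ that contains $d_2$ can be rearranged by \eqref{comm} so that $d_2$ acts first. Applied to $\theta_1$, it is then $O(c^\alpha)$ by \eqref{hodo}. The same holds for words that contain $d_1$, applied to $\theta_2$. The remaining quantity $X=d_1^{N+1}\theta_1$ satisfies
\[
d_2X=\bigl(F'+(N+1)(G-1)\bigr)X+O(c^\alpha),\qquad X|_{B_1}=0 .
\]
By \eqref{Fid}, the coefficient is less than $-1$ for small $c$. Hence $X=O(c^\alpha)$, and the same holds for $d_2^{N+1}\theta_2$. Finally, by \eqref{speeds}, $c\partial_c$ and $c\partial_y$ are combinations of $d_1,d_2$ whose coefficients are smooth functions of the angles.
\end{proof}

\subsection{Return to the physical plane}
Put $n_j=(\cos\theta_j,\sin\theta_j)$, and let $\perp$ denote rotation by $\pi/2$. Define $v$, $q$, $\xi$ and $\Phi$ on $\cT$ by
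\begin{equation}\label{vdef}
d_jv=\frac c\kappa n_j,\quad v(P)=0,\qquad q\cdot n_1=q\cdot n_2=c,\qquad
\xi=v-q,\qquad \Phi=\xi\cdot v-\tfrac12|v|^2-h .
\end{equation}
The two equations for $v$ are compatible with \eqref{comm}, because $n_1^\perp+n_2^\perp=-k(n_1-n_2)$. Note that $v^2=y$. Set
\[
r_j=1+\kappa+\kappa p_j/k .
\]

\begin{proposition}\label{wedge}
The functions $r_j$ are bounded below by a positive constant, and $r_j-(1+\kappa)\in c^\alpha\cS$. The map $\xi$ is an immersion of $\cT$. In the local coordinates $\xi$,
\begin{equation}\label{hess}
\nabla\Phi=v,\qquad \nabla^2\Phi=\sum_jr_j^{-1}n_j\otimes n_j,\qquad
c\nabla=\kappa\sum_jr_j^{-1}n_jd_j,\qquad \cP(t\Phi)=0 .
\end{equation}
On $B_1$, the function $\Phi-\Phi^1$ vanishes together with its gradient, its Hessian is $r_2^{-1}n_2\otimes n_2$, and $n_2$ points into $\cT$. The symmetric statement holds on $B_2$.

The map $\xi$ extends continuously to $c=0$. The image $\cV$ of that side is a Lipschitz graph over the $\xi^2$-axis that joins $\nu_1/\kappa$ to $\nu_2/\kappa$. It lies in the disc $|\xi|\le1/\kappa$ and in the convex cone spanned by $\nu_1,\nu_2$.
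\end{proposition}

\begin{proof}
We have $q\cdot n_1^\perp=c/k=-q\cdot n_2^\perp$. Differentiating $q\cdot n_j=c$ and using \eqref{hodo}, we get
\begin{equation}\label{dxi}
n_i\cdot d_j\xi=\frac c\kappa r_j\,\delta_{ij}.
\end{equation}
Apply \eqref{comm} to $\xi$ and take the scalar product with $n_1$. This gives $d_2r_1=(G+F\cot\vartheta)r_1-r_2p_1/\sin\vartheta$, that is,
\[
d_2r_1=\Bigl(G+F\cot\vartheta-\frac{kr_2}{\kappa\sin\vartheta}\Bigr)r_1+\frac{k(1+\kappa)}{\kappa\sin\vartheta}\,r_2,
\qquad r_1|_{B_1}=1+\kappa .
\]
A symmetric equation holds for $r_2$. The last coefficient is positive, so neither function can be the first to vanish. By Proposition~\ref{decay}, $r_j-(1+\kappa)\in c^\alpha\cS$, and the uniform lower bound follows.

Now \eqref{dxi} shows that $\xi$ is an immersion. It also gives the formulas for $c\nabla$ and for $\nabla v$. Since $d_jh=-q\cdot d_jv$, we have $d\Phi=v\cdot d\xi$. Moreover,
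\[
t\,\cP(t\Phi)=\sum_jr_j^{-1}\bigl((q\cdot n_j)^2-c^2\bigr)=0 .
\]
On $B_1$ we have $n_1=\nu_1$ and $r_1=1+\kappa$. There $(\xi,v,c)$ satisfies \eqref{planar}, which proves the matching statements.

By \eqref{vdef} and \eqref{speeds}, $v$ is Lipschitz in $(c,y)$, and $|v|\le(1-c)/\kappa$. Since $q=O(c)$, the arc $\cV$ is $y\mapsto(v^1(0,y),y)$. Finally, $v\cdot\nu_1^\perp$ vanishes on $B_1$ and increases along the $d_2$-curves, because $\theta_2+\vartheta_0/2$ lies between $\vartheta_0$ and $\vartheta_*$. By symmetry, $v$ lies in the cone.
\end{proof}

By \eqref{hess}, symbols can equally be defined with $c\nabla_\xi$. Until Section~\ref{sec:assemble} all constructions are local, and we treat regions as immersed in spacetime. Injectivity is proved there.

\section{Profiles and approximate solutions}\label{sec:approx}

Extend $\phi_0$ and $c_0>0$ smoothly to $\R^2$, so that they are constant outside a compact set. Let $\phi^\circ$ be the corresponding smooth solution of \eqref{pot} on $[0,T]\times\R^2$; see \cite{Ma2}. It will be the solution in the core.

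\subsection{The fan along a side}\label{sec:fan}
Continue a side beyond its ends to a closed immersed curve $\Gamma(\ell)$, parametrized by arclength. Extend $\nu$ and $V$ accordingly. Introduce coordinates $(t,z,\ell)$ by
\[
x=\Gamma(\ell)+tV(\ell)-r\nu(\ell),\qquad r=tz,\qquad 0<z\le2\max z_0,\qquad z_0(\ell)=c_0(\Gamma(\ell))/\mu .
\]
The gradients $\nabla r$ and $\nabla\ell$ are smooth functions of $(t,r,\ell)$. At $t=r=0$ they equal $-\nu$ and $\Gamma'$. Let $Z=z\partial_z$. Let $\cS_\Gamma$ be the space of functions of $(z,\ell)$ for which all derivatives $Z^i\partial_\ell^j$ are bounded.

The function $\phi^\flat=\phi_0(\Gamma)+\frac t2|V|^2-rV\cdot\nu$ satisfies
\begin{equation}\label{flat}
d\phi^\flat=V\cdot dx-\tfrac12|V|^2dt-r(V'\cdot\nu)\,d\ell .
\end{equation}
We look for $\bar\phi=\phi^\flat+tz^2\psi(t,z,\ell)$. Since $\partial_t+V\cdot\nabla$ is the time derivative at fixed $(r,\ell)$, its velocity and enthalpy are $V+z\mathsf v$ and $z^2\mathsf h$, where
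\begin{equation}\label{fanfields}
\begin{gathered}
\mathsf v=(2+Z)\psi\,\nabla r+t(z\partial_\ell\psi-V'\cdot\nu)\nabla\ell,\qquad
\mathsf h=(1+Z-t\partial_t)\psi-\tfrac12|\mathsf v|^2,\\
tD_t=t\partial_t+(\mathsf v\cdot\nabla r-1)Z+tz(\mathsf v\cdot\nabla\ell)\partial_\ell,\qquad
t\nabla v=\nabla r\otimes(1+Z)\mathsf v+t\nabla\ell\otimes(V'+z\partial_\ell\mathsf v).
\end{gathered}
\end{equation}
Hence the residual $R[\psi]=tz^{-2}\cP(\bar\phi)$ is a polynomial in $\psi$ and its derivatives along $t\partial_t$, $Z$ and $\partial_\ell$. Its coefficients are smooth up to $t=0$ and $z=0$.

\begin{proposition}\label{fanapprox}
There is $\psi\in C^\infty([0,T];\cS_\Gamma)$ with Taylor series $\sum_{l\ge0}t^l\psi_l$ and with the following properties.

\textup{(a)} $\psi_0=1/(2(1+\kappa))$ and $Z\psi_1=O(z^{1/4})$.

\textup{(b)} $R[\psi]$ vanishes to infinite order at $t=0$, as a function with values in $\cS_\Gamma$.

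\textup{(c)} Near $z=z_0$ we have $(\bar\phi-\phi^\circ)/t=b\,(z-\bar z(t,\ell))^2+\fm(t,\ell)$. Here $b>0$, $\bar z$ and $\fm$ are smooth, $\bar z(0,\cdot)=z_0$, and $\fm$ vanishes to infinite order at $t=0$.
\end{proposition}

\begin{proof}
For $\psi=\psi_0$ and $t=0$ we have $\mathsf v=-\nu/(1+\kappa)$, $2\kappa\mathsf h=\mu^2$ and $R=0$. A direct calculation gives
\[
\frac{\bar\phi-\phi^\circ}{t}\Big|_{t=0}=\frac{(z-z_0)^2}{2(1+\kappa)} .
\]
So for every $\psi$ with leading term $\psi_0$, the function $(\bar\phi-\phi^\circ)/t$ has a nondegenerate critical point $\bar z$ in the variable $z$. Let $\fm$ be its critical value.

Suppose that $R$ and $\fm$ are $O(t^l)$, with $l\ge1$. By \eqref{fanfields}, adding $t^l\psi_l$ to $\psi$ changes them, modulo $t^{l+1}$, by
\begin{equation}\label{fanode}
-2\mu(l+1)\,t^l\,(Z+1-l\beta)\psi_l\qquad\text{and}\qquad t^lz_0^2\,\psi_l(z_0,\ell).
\end{equation}
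To cancel both errors we solve $(Z+1-l\beta)\psi_l=f\in\cS_\Gamma$ with a prescribed value $g(\ell)$ at $z_0$:
\[
\psi_l=\Bigl(\frac z{z_0}\Bigr)^{l\beta-1}g+\int_{z_0}^z\Bigl(\frac z{z'}\Bigr)^{l\beta-1}f(z',\ell)\,\frac{dz'}{z'} .
\]
This belongs to $\cS_\Gamma$, because $l\beta>1$. For $l=1$ the source is smooth up to $z=0$. So $Z\psi_1$ solves the same equation with a source $O(z)$. Since $\beta-1\ge\frac12$, this gives (a). Borel's lemma in the Fr\'echet space $\cS_\Gamma$ provides $\psi$.
\end{proof}

We call $\{z=\bar z\}$ the \emph{approximate front}. The sound speed of $\bar\phi$ is $\mu z(1+O(t))$.

\subsection{The linearized problem in the interaction region}
In the rest of this section, $c$, $v$, $q$ and $h$ refer to the wedge flow. The linearization of $\cP$ at $t\Phi$ maps $t^\sigma W(\xi)$ to $t^{\sigma-2}\cL_\sigma W$, where
\begin{equation}\label{Lsigma}
\cL_\sigma=(\sigma-1+q\cdot\nabla+2\kappa\dv v)(\sigma+q\cdot\nabla)-\nabla h\cdot\nabla-c^2\Delta .
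\end{equation}
By \eqref{hess},
\[
q\cdot\nabla=\kappa\sum_jr_j^{-1}d_j,\qquad \dv v=\sum_jr_j^{-1},\qquad \nabla c=-\kappa\sum_jr_j^{-1}n_j .
\]
The terms $d_1^2$ and $d_2^2$ cancel exactly in \eqref{Lsigma}. Put $\sd=\frac12(d_1+d_2)$ and $\Box=\frac12(d_1d_2+d_2d_1)$. Modulo coefficients in $c^\alpha\cS$, we may replace $r_j$ by $1+\kappa$, replace $n_1\cdot n_2$ by $-\kappa$, and treat $n_j$ as constant. This gives
\[
\cL_\sigma\equiv2\mu\kappa\,\Box+2\mu(2\sigma+\kappa)\,\sd+\sigma(\sigma-1+4\mu).
\]
Conjugation by $c^2$ replaces $d_j$ by $d_j-2$. Therefore
\begin{equation}\label{model}
c^{-2}\cL_\sigma(c^2\psi)\equiv2\mu\kappa\,(\Box+S\sd+\Pi)\psi,\qquad
S=\frac{2\sigma}\kappa-3,\qquad
\Pi=\frac{(1+\kappa)\sigma(\sigma-1)-4\kappa\sigma+4\kappa^2}{2\kappa^2}.
\end{equation}
The exact coefficient of $\Box$ is $2\kappa^2(1-\cos\vartheta)/(r_1r_2)$, which is bounded below. We have
\begin{equation}\label{roots}
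\kappa^2(S^2-4\Pi)=2(1-\kappa)\sigma(\sigma+1)+\kappa^2>0,\qquad
\Pi|_{\sigma=2}=\frac{(1-\kappa)(1-2\kappa)}{\kappa^2}.
\end{equation}
For $\sigma\ge2$, the quantity $\Pi$ increases with $\sigma$, and $S\ge5$. So the smaller root $m$ of $m^2-Sm+\Pi=0$ satisfies $0\le m<S/2$. It vanishes only for $\sigma=\gamma=2$.

\begin{lemma}\label{linear}
Let $\sigma\ge2$ and $f\in\cS$. Let $g_j$ be symbols on $B_j$ with $g_1(P)=g_2(P)$. If $\sigma=\gamma=2$, assume also that $f=0$ and $d_jg_j=O(c^\alpha)$. Then the solution of
\[
\cL_\sigma(c^2\psi)=c^2f\quad\text{in }\cT,\qquad \psi=g_j\quad\text{on }B_j,
\]
belongs to $\cS$.
\end{lemma}

\begin{proof}
The linear Goursat problem has a unique smooth solution, so only small $c$ matters. By \eqref{comm} and \eqref{model},
\begin{equation}\label{d2d1}
d_2d_1\psi+A_1d_1\psi+A_2d_2\psi+A_0\psi=\tilde f .
\end{equation}
Here $\tilde f$ is $f$ times a symbol, and $A_1-\frac{S+1}2$, $A_2-\frac{S-1}2$, $A_0-\Pi$ lie in $c^\alpha\cS$. The functions $X_j=(d_j+m)\psi$ satisfy
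\[
d_2X_1=-\tfrac{S+1}2X_1-\bigl(\tfrac{S-1}2-m\bigr)X_2+O(c^\alpha)(|X_1|+|X_2|+|\psi|)+\tilde f,
\qquad d_1\psi=-m\psi+X_1,
\]
and $X_2$ satisfies the symmetric equation. The value of $X_j$ on $B_j$ is determined by $g_j$. Note that $|\frac{S-1}2-m|\le\frac{S+1}2-1$.

If $m>0$, let $E=\max(|X_1|,|X_2|,\frac m2|\psi|)$. Where $|X_1|=E$ we have $d_2|X_1|\le-E+Cc^\alpha E+C$, and similarly for $X_2$. Where $\frac m2|\psi|=E$ we have $d_1|\psi|\le-E$. Hence $E$ cannot reach a new large maximum when $c$ is small, and it is bounded.

If $m=0$, let $E=\max(c^{-\alpha/2}|X_1|,c^{-\alpha/2}|X_2|,|\psi|)$. The weighted data on $B_j$ are bounded by assumption. Where the first entry equals $E$, its $d_2$-derivative is at most $(-1+\frac\alpha2+Cc^{\alpha/2})E<0$. The second entry is treated in the same way. Also $d_1|\psi|\le c^{\alpha/2}E$, and $c^{\alpha/2}$ is integrable in $\tau$. So $E$ is again bounded.

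Suppose now that all words of length at most $N\ge1$ are bounded on $\psi$. By \eqref{comm} and \eqref{d2d1}, so are the words of length $N+1$ that contain both letters. Moreover,
\[
d_2(d_1^{N+1}\psi)=\bigl(-A_1+N(G-1)\bigr)d_1^{N+1}\psi+O(1).
\]
The coefficient is less than $-1$ for small $c$, and the data on $B_1$ are bounded. So $d_1^{N+1}\psi$ is bounded. By symmetry, so is $d_2^{N+1}\psi$.
\end{proof}

\subsection{Matching along the characteristic sides}\label{sec:match}
Enlarge $\cT$ to $\cT^+$ by attaching, in the $\xi$-plane, a collar of width $\delta c$ along $B_1\cup B_2$. Seeley's operator \cite{Se}, applied on the scale $c$, extends symbols from $\cT$ to $\cT^+$. We extend $c$ and $\Phi$ in this way, so that $(\Phi-\Phi^j)/c^2$ is a symbol near $B_j$.

Let $\bar\phi^1,\bar\phi^2$ be the approximate fans of the two sides at the corner, with $\ell=0$ at the corner.

\begin{lemma}\label{fancorner}
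Near $B_j$ we have $\bar\phi^j=t\Phi^j+t^2c^2\psi^j(t,\xi)$, where $\psi^j$ is smooth up to $t=0$ with values in the symbols. On $B_j$, $d_j\psi^j(0,\cdot)=O(c^\alpha)$.
\end{lemma}

\begin{proof}
Put $J=V(0)=\nu_j/\kappa$, $\zeta=(J-\xi)\cdot\nu_j$ and $\ell=t\eta$. Then
\[
\xi=\Gamma(t\eta)/t+V(t\eta)-z\nu(t\eta).
\]
On bounded sets this is a smooth $O(t)$ perturbation of an isometry, and it sends $(z,\eta)=(0,0)$ to $J$ for every $t$. So $\eta$ is smooth in $(t,\xi)$, and $z=\zeta+t\zeta_1(t,\xi)$ with $\zeta_1$ smooth and $\zeta_1(t,J)=0$.

The function $\phi^\flat$ is smooth in $(t,x)$. By \eqref{flat}, it agrees to first order with $J\cdot x-\frac t2|J|^2$ along the ray $x=tJ$. Hence
\[
\bar\phi^j/t=J\cdot\xi-\tfrac12|J|^2+tQ(t,\xi)+z^2\psi(t,z,t\eta),
\]
where $Q$ is smooth and vanishes to second order at $\xi=J$. At $t=0$ the right side is $\Phi^j$.

On $B_j$ we have $\xi-J=-c(\mu^{-1}\nu_j\pm k^{-1}\nu_j^\perp)$. So near $B_j$, both $\zeta$ and $|\xi-J|$ are comparable to $c$. This proves the first assertion.

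The function $c^2\psi^j(0,\xi)$ is the sum of $\zeta^2\psi_1(\zeta,0)$ and a smooth function that vanishes to second order at $J$. On $B_j$ we have $\zeta=c/\mu$ and $d_jk=O(c^\alpha)$. The second assertion now follows from Proposition~\ref{fanapprox}(a).
\end{proof}

Near $B_1$ use coordinates $(\tau,u)$ defined by $\xi=\xi(\tau)+u\,c(\tau)n_2(\tau)$, where $\xi(\tau)$ parametrizes $B_1$ and its continuation past $P$. Use the symmetric coordinates near $B_2$.

Let $\bar\phi=t\Phi+t^2c^2\psi$, with any $\psi\in C^\infty([0,T];\cS(\cT^+))$. By Proposition~\ref{wedge}, the function $(\bar\phi-\bar\phi^j)/(tc^2)$ has, at $t=0$, a uniformly nondegenerate minimum in $u$ at $u=0$, with value $0$. By the implicit function theorem,
\begin{equation}\label{morse}
\frac{\bar\phi-\bar\phi^j}{tc^2}=b_j\bar u_j^2+\fm_j(t,\tau),\qquad \bar u_j=u+O(t),\qquad b_j\ge C^{-1}.
\end{equation}
Here $b_j$, $\bar u_j$ and $\fm_j$ are smooth in $t$ with values in the symbols.

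\begin{proposition}\label{cornerapprox}
One can choose $\psi$ so that the following hold.

\textup{(a)} Every Taylor coefficient at $t=0$ of $tc^{-2}\cP(\bar\phi)$ vanishes on $\cT$.

\textup{(b)} Every Taylor coefficient of $\fm_j$ vanishes on $B_j$.

\textup{(c)} The point $P'(t)$ at which $\bar u_1=\bar u_2=0$ lies within $O(t^\infty)$ of the intersection point $\bar P(t)$ of the two approximate fronts.
\end{proposition}

\begin{proof}
Since $q/c$ and $\nabla v$ are symbols, $tc^{-2}\cP(\bar\phi)$ is smooth in $t$ with values in the symbols. Let $l\ge1$. Suppose that the coefficients of order less than $l$ vanish in (a) and (b); this holds for $l=1$. Let $R_l$ and $\fm_{j,l}$ be the coefficients of order $l$. Adding $t^{l+1}c^2\psi_l$ to $\bar\phi$ changes them by $c^{-2}\cL_{l+1}(c^2\psi_l)$ and $\psi_l|_{B_j}$, and leaves the lower coefficients unchanged. So we must solve
\begin{equation}\label{goursat}
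\cL_{l+1}(c^2\psi_l)=-c^2R_l,\qquad \psi_l|_{B_j}=-\fm_{j,l}.
\end{equation}

We check that $\fm_{1,l}(P)=\fm_{2,l}(P)$. Both $P'(t)$ and $\bar P(t)$ are smooth and equal $\xi(P)$ at $t=0$. The lower coefficients of $\fm_j$ vanish on $B_j$, and hence vanish to infinite order at $P$. So at $P'(t)$,
\[
\fm_j=t^l\fm_{j,l}(P)+O(t^{l+1}),\qquad \partial_\tau\fm_j=O(t^l).
\]
Put $D=(\bar\phi^2-\bar\phi^1)/t$. By \eqref{morse}, at $P'(t)$ we have $\nabla_\xi D=O(t^l)$ and $D=c^2(\fm_1-\fm_2)$. By Proposition~\ref{fanapprox}(c), both $D$ and $\nabla_\xi D$ are $O(t^\infty)$ at $\bar P(t)$. At $t=0$ the Hessian of $D$ is
\[
(\nu_2\otimes\nu_2-\nu_1\otimes\nu_1)/(1+\kappa),
\]
which is invertible. Therefore $P'-\bar P=O(t^l)$ and $D(P')=O(t^{2l})$. Since $2l>l$, the two coefficients agree at $P$.

Lemma~\ref{linear} now solves \eqref{goursat} in $\cS$. Its additional hypothesis holds for $l=1$. Indeed, starting from $\bar\phi=t\Phi$, we have $R_1=0$ and $-\fm_{j,1}=\psi^j(0,\cdot)$, so Lemma~\ref{fancorner} applies. Extend each $\psi_l$ to $\cT^+$ and apply Borel's lemma. The estimate $P'-\bar P=O(t^l)$ for every $l$ gives (c).
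\end{proof}

By Taylor's formula, the quantities in (a) and (b) are $O(t^\infty)$, with all scaled derivatives, also at points within distance $Ctc$ of $\cT$ and $B_j$.

\section{From approximate to exact solutions}\label{sec:exact}

\subsection{Scaled charts}
Let $\bar\phi$ be one of the approximate solutions of Section~\ref{sec:approx}. Let $\bar v$, $\bar c$ and $\bar D_t$ be its velocity, sound speed and material derivative. A function is \emph{tame} if all its iterated derivatives along $t\bar D_t$, $t\bar c\,\partial_{x_1}$ and $t\bar c\,\partial_{x_2}$, including the function itself, are bounded. It is \emph{negligible} if they are all $O(t^N)$ for every $N$.

In a fan these three fields are equivalent to $t\partial_t$, $Z$ and $tz\partial_\ell$, by \eqref{fanfields}. In an interaction region they are equivalent to $t\partial_t$ and $c\nabla_\xi$. Near $B_j$ the two notions agree. In both cases $t\nabla\bar v$, $t\nabla\bar c$ and $t\bar D_t\log\bar c$ are tame. So is $t\bar D_t\bar v/\bar c=-t\nabla\bar c/\kappa$.

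For a point $p=(t_p,x_p)$ define the chart
\[
\Lambda_p(s,Y)=\bigl(t_p(1+s),\ x_p+t_ps\,\bar v(p)+t_p\bar c(p)Y\bigr).
\]
Pull a potential back by $\Lambda_p$, subtract the potential of the pressureless stream with velocity $\bar v(p)$, and divide by $t_p\bar c(p)^2$. This leaves \eqref{pot} unchanged and multiplies the residual by $t_p/\bar c(p)^2$. After this rescaling, $\bar\phi$ has velocity $0$ and sound speed $1$ at the origin.

By the bounds just listed, there is $\varrho>0$ with the following property. For all $p$ in the fan or the interaction region, $\bar\phi$ is defined on the image of the ball $\{|(s,Y)|<\varrho\}$, and the rescaled potentials are bounded in every $C^k$ on this ball, uniformly in $p$. In particular, the charts never reach the vacuum. A function is tame exactly when it is uniformly bounded in every $C^k$ in the charts. None of this changes, for small $T$, if we add to $\bar\phi$ a term $t\bar c^2w$ with $w$ negligible.

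\subsection{Two iteration lemmas}

\begin{lemma}\label{cauchy}
Let $\cR$ be a closed region on which $\bar\phi$ has the properties above. Assume that no future-directed causal curve of the acoustic metric of $\bar\phi$ leaves $\cR$. Assume that $t\bar c^{-2}\cP(\bar\phi)$ is negligible on $\cR$ and vanishes to infinite order on its lateral boundary in the gas. Then, for small $T$, there is a negligible $w$ that vanishes outside $\cR$ and satisfies $\cP(\bar\phi+t\bar c^2w)=0$ in $\cR$.
\end{lemma}

\begin{proof}
Let $\chi_0$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\delta>0$ we solve
\begin{equation}\label{trunc}
\cP(\bar\phi+t\bar c^2w)-\cP(\bar\phi)=-\chi_0(t/\delta)\,1_{\cR}\,\cP(\bar\phi),\qquad w=0\ \text{ for }t\le\delta .
\end{equation}
The source is smooth. After multiplication by $t\bar c^{-2}$, it is negligible uniformly in $\delta$. Outside $\cR$, a solution $w$ satisfies a homogeneous linear wave equation with the principal part of $\bar\phi$. Hence it vanishes there.

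Decrease $\varrho$ so that the characteristic speeds of $\bar\phi$ in the charts are less than $2$. Put $\theta=\varrho/12$, and consider in each chart the truncated cone
\[
K=\{-\theta\le s\le0,\ |Y|\le\varrho/4-3s\}.
\]
We use the standard local theory of symmetric hyperbolic systems \cite{Ma2}, applied to $(w,\partial w)$. There is $\epsilon_0>0$ such that data and source of size at most $\epsilon_0$ in $H^3$ produce a unique solution in $K$. For every $k\ge3$, its $H^k$ norm on the top of $K$ is at most $C_k$ times the $H^k$ norms of the data and the source. The constants are the same in all charts. By uniqueness, the solutions in different cones agree where they overlap.

Let $M_k(t)$ be the supremum of the $H^k$ norms of $(w,\partial w)$ on the tops of the cones with $p\in\cR$ and $t_p\le t$. The part of the base of a cone that lies in $\cR$ is covered by a bounded number of such tops. The changes of chart are uniformly bounded. Thus, as long as $t$ and $M_3((1-\theta)t)$ are small, the solution continues to time $t$, and
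\begin{equation}\label{iter}
M_k(t)\le C_kM_k((1-\theta)t)+C_{k,N}t^N\qquad\text{for all }k\ge3\text{ and all }N .
\end{equation}
Here $C_k$ does not depend on $N$. Take $N$ so large that $C_k(1-\theta)^N\le\frac12$. Induction from $t\le\delta$ gives $M_k(t)\le2C_{k,N}t^N$. For $k=3$ this preserves the required smallness up to a time $T$ independent of $\delta$. For larger $k$ no further smallness is needed. The equation controls the higher time derivatives. Let $\delta\to0$ and apply the Arzel\`a--Ascoli theorem.
\end{proof}

We call the approximate front, the surfaces $\{\bar u_j=0\}$, and their negligible perturbations \emph{faces}. A face of a fan has coordinates $(\log t,\ell)$. A face of an interaction region has coordinates $(\log t,\tau)$. We shift $\tau$ by $O(t)$ so that the face begins at $\tau=0$, and we call this curve its \emph{edge}. A tame vector field $L$ tangent to a face is \emph{forward} if $L\log t=1$ and, in the second case, $L\tau\ge C^{-1}$.

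\begin{lemma}\label{transport}
On a face consider the equation
\[
Lf=Af+g+Q(f,df).
\]
Here $L$ is forward, $A$ is tame and $g$ is negligible. The function $Q$ is smooth in the charts, with uniform bounds, and vanishes to second order at $(f,df)=0$. If the face has an edge, prescribe negligible data on it. Then there is a negligible solution for small $T$. If $Q=0$, there is no need to decrease $T$.
\end{lemma}

\begin{proof}
Use $\log t$ as the evolution variable on a face of a fan, and $\tau$ on a face of an interaction region. While the $C^2$ norm is small, the method of characteristics solves the equation over a step of fixed length. Apart from the contribution of $g$, a step multiplies the $C^k$ norm by at most a constant $C_k$. Going back one step along a characteristic multiplies $t$ by at most a fixed factor $1-\theta<1$. So the supremum of the local $C^k$ norms over times up to $t$ satisfies \eqref{iter}.

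In the first case, cut off $g$ near $t=0$ and argue as in Lemma~\ref{cauchy}. In the second case, use induction on the number of steps from the edge. Smallness is needed only for $k=2$, and not at all if $Q=0$.
\end{proof}

\subsection{Attaching a fan or an interaction region}
We apply the next proposition first to the fans and then to the corners.

For a fan there is one face. We put $\bar u_1=\bar z-z$ and $\phi_1=\phi^\circ$.

For a corner there are two faces $\{\bar u_j=0\}$. We let $\phi_j$ be the exact fan of side $j$, and $\cF_j$ its exact front. We continue $\phi_j$ smoothly across $\cF_j$ as a negligible perturbation of $\bar\phi^j$.

In both cases, by Propositions~\ref{fanapprox} and~\ref{cornerapprox}, the residual $t\bar c^{-2}\cP(\bar\phi)$ is negligible, and along the faces
\begin{equation}\label{A}
\frac{\bar\phi-\phi_j}{t\bar c^2}=b_j\bar u_j^2+\text{negligible},\qquad b_j\ge C^{-1},\qquad t\bar D_t\bar u_j\ge C^{-1},
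\end{equation}
with tame $b_j$. For the last inequality, use $t\bar D_tz=-\mu z+O(t)$ at the front and $q\cdot n_j=c$ at a corner.

\begin{proposition}\label{attach}
For small $T$ there are characteristic surfaces $\cC_j$ of $\phi_j$ at negligible distance from $\{\bar u_j=0\}$. In the region $\cR$ that they bound, there is a solution $\phi=\bar\phi+t\bar c^2w$ of \eqref{pot} with $w$ negligible. The function $\phi-\phi_j$ vanishes on $\cC_j$ together with its gradient. At a corner, both surfaces issue from the curve $\mathcal E=\cF_1\cap\cF_2$.
\end{proposition}

\begin{proof}
We treat a corner. For a fan, omit the second face and every statement about the edge.

\smallskip\emph{1. The characteristic surfaces.}
Let $\mathfrak g(du,du)=t^2\bigl((D_tu)^2-c^2|\nabla u|^2\bigr)$, formed with the velocity and sound speed of $\phi_j$. Subtract the equations for $\bar\phi$ and $\phi_j$ on $\{\bar u_j=0\}$. By \eqref{A}, the function $\mathfrak g(d\bar u_j,d\bar u_j)$ is negligible there.

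The eikonal equation for a graph $\bar u_j=f$ over this face therefore has the form in Lemma~\ref{transport}. The field $L$ is the tangential part of $\mathfrak g(d\bar u_j,\cdot)$, normalized by $L\log t=1$. For $j=1$, up to $O(t)$ it equals
\[
t\partial_t+(q-cn_2)\cdot\nabla_\xi=t\partial_t+\mu(1-\cos\vartheta)\,d_1 ,
\]
so it is forward. By Proposition~\ref{cornerapprox}(c), the curve $\mathcal E$ is at negligible distance from both faces. It thus provides negligible edge data, and Lemma~\ref{transport} gives $\cC_j$.

The surface $\cC_j$ enters the fan $j$ transversally to $\cF_j$ and stays in it. So $\phi_j$ is an exact solution along $\cC_j$. On $\mathcal E$ the potentials $\phi^\circ,\phi_1,\phi_2$ have the same gradient, and only two characteristic planes contain the tangent of $\mathcal E$. It follows that, along $\mathcal E$, the surface $\cC_1$ is tangent to $\cF_2$ and $\cC_2$ is tangent to $\cF_1$.

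Choose tame defining functions $u_j$ of $\cC_j$ that are positive in $\cR$ and bounded below away from $\cC_j$. Near each face, complete $u_j$ to a system of coordinates, which near $\mathcal E$ is $(u_1,u_2,\log t)$. Let $\chi$ be a cutoff with small support that equals $1$ near $0$.

\smallskip\emph{2. Exact matching.}
Put $e_j=(\phi_j-\bar\phi)/(t\bar c^2)$. Let $T_j$ denote the Taylor polynomial of degree one in $u_j$ at $u_j=0$, multiplied by $\chi(u_j)$. By \eqref{A}, $T_je_j$ is negligible.

The function $\phi_1-\phi^\circ$ vanishes to second order on $\cF_1$, which is tangent to $\{u_2=0\}$ along $\mathcal E$. So its Taylor expansion in $(u_1,u_2)$ at $\mathcal E$ contains none of the terms $1,u_1,u_2,u_1u_2$. The same is true of $\phi_2-\phi^\circ$. Hence $T_1T_2(e_1-e_2)=0$. Replace $\bar\phi$ by
\[
\bar\phi+t\bar c^2\,(T_1e_1+T_2e_2-T_1T_2e_1).
\]
Now $\bar\phi-\phi_j=O(u_j^2)$ for both $j$, and both faces are characteristic for $\bar\phi$. On a characteristic surface the equation does not involve the second transversal derivative. So the residual $R=t\bar c^{-2}\cP(\bar\phi)$ vanishes on both faces. It is still negligible.

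\smallskip\emph{3. A residual that vanishes to infinite order.}
Suppose that $R=u_1^iu_2^lR'$ with $i,l\ge1$ and $R'$ negligible. Add $t\bar c^2\chi(u_1)u_1^{i+1}f$ to $\bar\phi$, where $f$ is a function on $\cC_1$. Since $\mathfrak g(du_1,du_1)=O(u_1)$, the coefficient of $u_1^i$ in the new residual is
\[
(i+1)A_1\,Lf+A_2f+A_3f^2+u_2^lR'|_{\cC_1}.
\]
Here $L$ is the forward generator of $\cC_1$, the $A$'s are tame, and $|A_1|\ge C^{-1}$. Moreover $A_3=0$ unless $i=1$.

By Lemma~\ref{transport} this coefficient vanishes for a negligible $f$ with $f=0$ on the edge. Since $L$ is transversal to the edge, $f=O(u_2^{l+1})$. Because $\cC_2$ is characteristic, the new residual is still $O(u_2^l)$. It is therefore divisible by $u_1^{i+1}u_2^l$. The correction is divisible by $u_1^2u_2^2$, so the matching is preserved.

Alternate this step between the two faces. Only the first step on each face is nonlinear, so $T$ is decreased only twice. Group the corrections in pairs. This gives negligible functions $w_N$, $N\ge2$, with $w_N$ divisible by $(u_1u_2)^N$. Choose $\epsilon_N$ so small that $\chi(u_1u_2/\epsilon_N)w_N$ and its scaled derivatives of order less than $N$ are at most $2^{-N}t^N$. The sum of these terms is negligible. After adding it, the residual vanishes to infinite order on both faces. Extend the corrections outside $\cR$ by Seeley's operator.

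\smallskip\emph{4. Removal of the residual.}
The faces are characteristic and $\bar D_tu_j>0$ on them. So future-directed timelike vectors point strictly into $\cR$. Hence no future-directed causal curve leaves the closed set $\cR$, and Lemma~\ref{cauchy} applies. Its correction vanishes to infinite order on the faces, so the matching is unchanged.
\end{proof}

\section{Completion of the solution and proof of Theorem~\ref{main}}\label{sec:completion}

\subsection{Assembling the regions}\label{sec:assemble}
Apply Proposition~\ref{attach} to every side and then to every corner. Fix a small $t>0$.

The fronts are $C^1$-close to the continued sides. They bound a curvilinear polygon, the core, on which we take $\phi^\circ$. Of each fan we keep the part between the surfaces $\cC_j$ at its two ends. In the fan coordinates each of these surfaces is a graph over $z$, which ends at $z=0$ over the corner. At each corner we take the interaction region.

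Glue these pieces along the fronts and the surfaces $\cC_j$, and add the arcs $z=0$ and $c=0$. We obtain a compact surface $M$ with boundary and a continuous map $\pi:M\to\R^2$. Across each interface the two pieces lie on opposite sides. At a point of $\mathcal E$, the four pieces fill the four sectors between two transversal directions. So $\pi$ is a local homeomorphism on the interior of $M$, and we orient $M$ by it.

In $\xi$, the interaction region differs from $\cT$ by $O(tc)$. Its vacuum side is therefore exactly $a+t\cV_a$, and $\pi$ maps $\partial M$ onto $\Gamma(t)$. Near a corner, in the frame of Section~\ref{sec:wedge}, the curve $\Gamma(t)$ is a Lipschitz graph over the second axis, by Proposition~\ref{wedge}. Elsewhere it is $C^1$-close to $\partial\Omega$. So $\pi$ is injective on $\partial M$, and $\Gamma(t)$ bounds a Lipschitz domain $\Omega(t)$.

The number of preimages of a point not on $\Gamma(t)$ equals the winding number of $\Gamma(t)$ about it. This is $1$ in $\Omega(t)$ and $0$ outside. A point of $\Gamma(t)$ has no interior preimage, because $\pi$ is open on the interior. Hence $\pi$ is a homeomorphism onto $\overline{\Omega(t)}$. Applied to a triangle with constant data, the same argument shows that the pieces of the wedge flow do not overlap.

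\subsection{Estimates, conservation laws and the initial trace}
The potentials match to first order on all interfaces, so $c$ and $v$ are continuous. In a fan, \eqref{fanfields} gives
\[
c=\mu z(1+O(t)),\qquad v=V-\frac{z}{1+\kappa}\,\nu+O(tz),\qquad t\nabla v=\frac{\nu\otimes\nu}{1+\kappa}+O(t).
\]
In an interaction region, a negligible function has bounded derivatives $\partial_t^i(c_a\nabla_\xi)^j$, even after division by $t$. This gives \eqref{expansion}, and hence
\[
c=c_a(1+O(t)),\qquad v=v_a+O(tc_a),\qquad t\nabla v=\nabla^2\Phi_a+O(t).
\]
Since $\nabla^2\Phi_a>0$, we have $\nabla v\ge-C$ in all regions. The bound $C/t$ follows because $t\nabla v$ and $t\nabla c$ are bounded and the equations hold.

Extend $(\rho,\rho v)$ by zero. It is locally Lipschitz in $\{t>0\}$. So \eqref{euler} and the energy identity, which hold almost everywhere, hold in distributions. The solution is bounded. It equals that of $\phi^\circ$ in the core, and vanishes outside $\Omega$, except on a set of area $O(t)$. So the data and the initial energy are attained.

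On bounded sets of $\xi$, each piece and each interface differs by $O(t)$ from the corresponding one of the wedge flow. Both solutions are uniformly Lipschitz in $\xi$, so \eqref{rate} follows. This proves (i)--(iii).

\subsection{Uniqueness}
We first extend $v$ into the vacuum by free streaming. Let $N(x')$ be the outer normal cone of $\overline\Omega$ at $x'$, with $N(x')=\{0\}$ at interior points. Since the corners are convex,
\[
w\cdot(x''-x')\le C|w|\,|x''-x'|^2\qquad\text{for }x',x''\in\overline\Omega,\ w\in N(x').
\]
For $x$ in a small fixed neighborhood $\mathcal O$ of $\overline\Omega$, let $x'$ minimize $\phi_0(x')+|x-x'|^2/(2t)$ over $\overline\Omega$. Then
\[
x=x'+tv_0(x')+w,\qquad w\in N(x'),\qquad |w|\le C\bigl(t+\operatorname{dist}(x,\Omega)\bigr).
\]
Any two representations of this form satisfy
\[
(x_1-x_2)\cdot(x_1'-x_2')\ge\bigl(1-C(t+|w_1|+|w_2|)\bigr)|x_1'-x_2'|^2 .
\]
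So, for small $T$ and $\mathcal O$, the point $x'$ is unique. It is locally Lipschitz in $(t,x)$, and $|\nabla x'|\le1+C(t+|w|)$.

The field $\hat v=(x-x')/t$ is constant along its own trajectories. Its gradient has symmetric part at least $-C(1+|w|/t)$. On $\Gamma(t)$ it equals $v$. On the arcs coming from the sides this follows from the definition of $V$. On the arcs coming from the corners it follows from $\cV_a-v_0(a)\subset N(a)$, which is part of Proposition~\ref{wedge}.

Set $v=\hat v$ and $h=0$ in $\mathcal O\setminus\Omega(t)$. Then $(v,h)$ is locally Lipschitz for $t>0$, and almost everywhere
\begin{equation}\label{ext}
D_tv+\nabla h=0,\qquad D_th+(\gamma-1)h\dv v=0 .
\end{equation}

Let $(\rho',v')$ be an admissible solution with $|v'|\le K$. By the continuity equation, the support of $\rho'$ spreads with speed at most $K$. On this support, $v$ is bounded and the symmetric part of $\nabla v$ is at least $-C_K$. Let $t_1$ be the largest time up to which the two solutions agree, and suppose $t_1<T$. Then the support of $\rho'$ stays in a compact subset of $\mathcal O$ up to some time $t_2>t_1$.

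Put $e(\rho)=\rho^\gamma/(\gamma(\gamma-1))$ and
\[
e(\rho'|\rho)=e(\rho')-e(\rho)-h\,(\rho'-\rho)\ge0,\qquad
\mathcal H(t)=\int\tfrac12\rho'|v'-v|^2+e(\rho'|\rho)\,dx .
\]
Test the momentum equation of $(\rho',v')$ with $v$, and its continuity equation with $\frac12|v|^2-h$, on a time interval $[\delta,t]$. Let $\delta\to0$. The terms at time $\delta$ converge to their initial values. Indeed, $(\rho',\rho'v')$ converges weakly to the data, and on its support the test functions are bounded and equal to those of $\phi^\circ$ outside a set of area $O(\delta)$. Using \eqref{ext} and the energy inequality, we obtain for almost every $t<t_2$
\[
\mathcal H(t)\le-\int_0^t\!\!\int\rho'\,\nabla v(v'-v,v'-v)+(\gamma-1)\,e(\rho'|\rho)\dv v\ dx\,dt'
\le C_K\int_0^t\mathcal H(t')\,dt' .
\]
Hence $\mathcal H=0$ up to $t_2$, which contradicts the choice of $t_1$. This proves (iv) and completes the proof of Theorem~\ref{main}. \qed

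\subsection{The Riemann problem}
\begin{proof}[Proof of Corollary~\ref{cor}]
Near the origin, each sector coincides with a curvilinear polygon with convex corners. Apply Theorem~\ref{main} to these polygons. It suffices to show that the gas regions are disjoint in a fixed disc $|x|<r$ for small $t$, since the sum of the solutions is then a solution there.

By Proposition~\ref{wedge}, the boundary of the $i$th wedge flow lies in $\widehat S_i$, and therefore so does the flow. Disjoint closed polyhedra are at positive distance from each other. So, for each $R$, part (i) of the theorem shows that the regions are disjoint in $|x|\le Rt$ when $t$ is small.

Take $R$ large and $r$ small. In $Rt\le|x|<r$, only adjacent regions can meet, and only near their common arc. There the two boundaries are $x+tV_\pm(x)$. Disjointness of the sets $\widehat S_i$ means that the normal components of $V_\pm$ separate strictly at the origin. They then separate strictly for $|x|<2r$. The convergence follows from \eqref{rate}.
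\end{proof}

\subsection{The threshold}\label{sec:threshold}
\begin{proof}[Proof of Proposition~\ref{sharp}]
Here $\frac12<\kappa<1$ and $\vartheta_0=\vartheta_*$. The angles $\theta_j$ are constant, so \eqref{model} holds with equality. Formula \eqref{fanode} remains valid, with $\beta>1$. For $\sigma=2$ we have $S>1$, and $\Pi<0$ by \eqref{roots}.

In every self-similar flow, $\Theta=h+\frac12|q|^2$ satisfies $\nabla\Theta=-q$ and $(2+q\cdot\nabla)\Theta=2h$. Since also $q\cdot\nabla h=-2\kappa h\dv v$, formula \eqref{Lsigma} gives
\[
\cL_2\Theta=2(1-2\kappa)h .
\]
Write $\Phi_1=\Theta-(1-2\kappa)c^2\psi$. Then $\cL_2(c^2\psi)=c^2/\kappa$. On $\cT$ the ratio $\Theta/c^2$ is bounded, so it suffices to show that $\psi$ is unbounded there.

In the core,
\[
\phi^\circ=\frac{|x|^2}{2(1+t)}-\frac1{2\kappa}\int_0^t(1+t')^{-4\kappa}\,dt',
\]
which gives $\psi=1/(2\kappa)$. In each fan the potential is the sum of $(x\cdot\nu_j^\perp)^2/(2(1+t))$ and a function of $(t,x\cdot\nu_j)$. So $\psi$ depends only on $c$ there. By \eqref{fanode} it solves $-4\mu(c\partial_c+1-\beta)\psi=1/\kappa$, and hence
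\[
\psi=\frac{1+\kappa-2\kappa c^{\beta-1}}{2\kappa(1-\kappa)} .
\]

On $\cT$, the function $\hat\psi=\psi-1/(2\mu\kappa^2\Pi)$ solves $(\Box+S\sd+\Pi)\hat\psi=0$. Its value $g(c)$ on $B_1$ and $B_2$ satisfies $g>0$ and $\sd g\ge0$. Rescale $y$ so that $\cT=\{|y|\le1-c\}$. Then $\sd=\partial_\tau$, $\Box=\partial_\tau^2-c^2\partial_y^2$, and $\partial_\tau\pm c\partial_y$ are tangent to the two sides. The integral $J(\tau)=\int_{|y|\le1-c}\hat\psi\,dy$ therefore satisfies
\[
J''+SJ'+\Pi J=2c\bigl(2\,\sd g+(S-1)g\bigr)>0,\qquad J(0)=0,\qquad J'(0)>0 .
\]
Since $\Pi<0$, the roots of $m^2-Sm+\Pi=0$ satisfy $m_-<0<m_+$. It follows that
\[
J(\tau)\ge J'(0)\,\frac{e^{-m_-\tau}-e^{-m_+\tau}}{m_+-m_-}\longrightarrow\infty\qquad(\tau\to\infty).
\]
So $\psi$ is unbounded on $\cT$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989), 173--230.
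\bibitem{BD} S. P. Bautin and S. L. Deryabin, The flow of ideal gas into a vacuum, Dokl. Akad. Nauk SSSR 273 (1983), 817--820.
\bibitem{CC} G.-Q. Chen and J. Chen, Stability of rarefaction waves and vacuum states for the multidimensional Euler equations, J. Hyperbolic Differ. Equ. 4 (2007), 105--122.
\bibitem{CF} G.-Q. Chen and M. Feldman, Global solutions of shock reflection by large-angle wedges for potential flow, Ann. of Math. 171 (2010), 1067--1182.
\bibitem{CL} S. Chen and D. Li, Cauchy problem with general discontinuous initial data along a smooth curve for 2-d Euler system, J. Differential Equations 257 (2014), 1939--1988.
\bibitem{CZ} X. Chen and Y. Zheng, The interaction of rarefaction waves of the two-dimensional Euler equations, Indiana Univ. Math. J. 59 (2010), 231--256.
\bibitem{CS} J.-F. Coulombel and P. Secchi, Nonlinear compressible vortex sheets in two space dimensions, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 85--139.
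\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, Arch. Rational Mech. Anal. 70 (1979), 167--179.
\bibitem{DP} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, Indiana Univ. Math. J. 28 (1979), 137--188.
\bibitem{JL1} J. Jia and T. Luo, Multi-dimensional structural stability of mixed Riemann configurations containing centered rarefaction waves and surfaces of discontinuities of gas dynamics, arXiv:2603.14696.
\bibitem{JL2} J. Jia and T. Luo, Multi-dimensional centered rarefaction waves of gas dynamics with vacuum state I, arXiv:2610.18177.
\bibitem{LS} G. Lai and W. Sheng, Wave interactions for the two-dimensional self-similar Euler equations of nonconvex gases, arXiv:2611.31980.
\bibitem{Le} L. E. Levine, The expansion of a wedge of gas into a vacuum, Proc. Cambridge Philos. Soc. 64 (1968), 1151--1163.
\bibitem{Li} J. Li, On the two-dimensional gas expansion for compressible Euler equations, SIAM J. Appl. Math. 62 (2002), 831--852.
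\bibitem{LYZ} J. Li, Z. Yang and Y. Zheng, Characteristic decompositions and interactions of rarefaction waves of 2-D Euler equations, J. Differential Equations 250 (2011), 782--798.
\bibitem{LZ} J. Li and Y. Zheng, Interaction of rarefaction waves of the two-dimensional self-similar Euler equations, Arch. Ration. Mech. Anal. 193 (2009), 623--657.
\bibitem{LiYu} T.-T. Li and W.-C. Yu, Boundary Value Problems for Quasilinear Hyperbolic Systems, Duke Univ. Math. Ser. V, 1985.
\bibitem{LY} T.-W. Luo and P. Yu, On the stability of multi-dimensional rarefaction waves I, II, Ann. PDE 11 (2025).
\bibitem{Ma1} A. Majda, The existence of multidimensional shock fronts, Mem. Amer. Math. Soc. 43 (1983), no. 281.
\bibitem{Ma2} A. Majda, Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables, Springer, 1984.
\bibitem{Re} A. D. Rendall, Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations, Proc. Roy. Soc. London Ser. A 427 (1990), 221--239.
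\bibitem{Se} R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, Proc. Amer. Math. Soc. 15 (1964), 625--626.
\bibitem{Ser} D. Serre, Expansion of a compressible gas in vacuum, arXiv:1504.01580.
\bibitem{Su} V. A. Suchkov, Flow into a vacuum along an oblique wall, J. Appl. Math. Mech. 27 (1963), 1132--1134.
\bibitem{ZZ} T. Zhang and Y. Zheng, Conjecture on the structure of solutions of the Riemann problem for two-dimensional gas dynamics systems, SIAM J. Math. Anal. 21 (1990), 593--630.
\end{thebibliography}

\end{document}
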